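\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\bb}{\mathbb{B}}
\newcommand{\tor}{\mathbb{T}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\En}{\mathsf{E}}
\newcommand{\en}{\mathsf{e}}
\newcommand{\ep}{\epsilon}

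\begin{document}
\title[Eguchi--Kawai reduction at every coupling]{The 't Hooft limit and Eguchi--Kawai reduction of Hamiltonian lattice gauge theory at every coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lattice gauge theory, large $N$ limit, Eguchi--Kawai reduction, master field, reflection positivity}
\subjclass[2020]{81T13, 81T25, 60B20, 46L54, 82B20}

\begin{abstract}
We prove that the vacuum energy density of $SO(N)$, $SU(N)$ and $U(N)$ lattice gauge theory, in the Hamiltonian formulation, converges in the 't Hooft limit in every dimension and at every coupling. We also prove that the limit is computed by a lattice with a single site. This is the Eguchi--Kawai reduction in its center-stabilized form. The limit is the minimum of an explicit functional built from splittings and mergers of loops. The proof uses no expansion in the coupling and assumes nothing about the symmetries of the vacuum.
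\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{intro}
Lattice gauge theory has two standard formulations. In that of Wilson \cite{wilson}, both space and time are discrete. In that of Kogut and Susskind \cite{ks}, time is continuous and the theory is specified by a Hamiltonian. Since the work of 't Hooft \cite{thooft}, it has been expected that both simplify when the size $N$ of the matrices tends to infinity with the coupling suitably rescaled.

Chatterjee \cite{chatterjee} made this precise for Wilson's $SO(N)$ theory at strong coupling, by expressing the limits of Wilson loop expectations as sums over trajectories of lattice strings. Other groups, other actions and stronger conclusions have since been obtained \cite{bcs, cps, jafarov, lemoine, nissim, szz}. Apart from the solvable case of two space-time dimensions \cite{levy}, the large $N$ limit has been constructed only at strong coupling. The continuum theory, however, is expected to emerge at weak coupling. The first two open problems in \cite{chatterjee} ask whether the solution can be simplified in the manner proposed by Eguchi and Kawai, and whether the limit exists at all couplings.

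Physicists have a precise picture of the answers. Eguchi and Kawai \cite{ek} argued that at $N=\infty$ the infinite lattice may be replaced by a single site. Bhanot, Heller and Neuberger \cite{bhn} found that this fails at weak coupling, because the center symmetry of the one-site model breaks. \"Unsal and Yaffe \cite{uy} proposed to restore the symmetry with a double-trace term. The arguments for reduction \cite{ek, kuy, uy} take for granted that the large $N$ limit exists and that translation symmetry is unbroken on the large lattice. Moreover, two theories that satisfy the same loop equations need not select the same solution. In the Hamiltonian formulation, the selection rule is expected to be the minimization of a classical energy \cite{js, yaffe82}, whose kinetic part was identified in \cite{aakr} with Voiculescu's free Fisher information. This principle is the basis of current numerical work \cite{liu, yaffe26}.

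This paper proves the picture for the Kogut--Susskind theory, in every dimension and at every coupling. The vacuum energy density converges, the limit is given by a variational formula on one site, and the center-stabilized one-site Hamiltonian has the same limit (Theorem \ref{main}). The plaquette expectations converge and agree outside a countable set of couplings. Without stabilization the reduction fails at weak coupling. To our knowledge, neither the existence of the limit nor the reduction was previously known at general coupling in three or more space-time dimensions.

Two limitations should be stated at the outset. First, continuous time is essential to the proof. For Wilson's isotropic action, which is the setting of \cite{chatterjee}, the existence of the limit at all couplings remains open. Second, we prove convergence of \emph{all} Wilson loops only on a fixed lattice and when the variational problem has a unique minimizer. This holds for generic actions. In general we show that every limit point is a mixture of minimizers.

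The proof has two parts. The first establishes the variational formula on a finite graph. Its difficulty is to produce good trial states for every large $N$, and this is done by maximizing a penalized entropy. The second shows that some minimizer on the torus is translation invariant. Here we tilt the ground state by a reflection positive weight which costs little energy and forces every Wilson loop to agree with its mirror images.

Section \ref{notation} defines the variational problem, and Section \ref{results} states the results.

\section{Notation, terminology and a functional of loops}\label{notation}
Throughout, $G_N$ is one of $SO(N)$, $SU(N)$ and $U(N)$, with the same choice for all $N\ge2$. Its Lie algebra is $\fg_N$ and its dimension is $D$. We write $\tr=N^{-1}\Tr$, $\ip{A,B}=\re\tr(A^*B)$ and $|A|^2=\ip{A,A}$. For tuples of matrices, inner products are summed over the components.

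\subsection{Loops and loop functions}
Let $\Lambda$ be a finite graph, in which an edge may join a vertex to itself. Each edge has two orientations $e$ and $e^{-1}$, and one of them is declared positive. Let $E^+$ be the set of positive edges, let $m=|E^+|$, and let $u(e)$ be the starting point of $e$. A \emph{loop} is a closed path with a specified starting point. Backtracks and paths of length zero are allowed.

A configuration is an element $Q$ of $M_N:=G_N^{E^+}$. Put $Q_{e^{-1}}=Q_e^{-1}$, and for a path $l=e_1\cdots e_n$ put $Q_l=Q_{e_1}\cdots Q_{e_n}$. The normalized Wilson loops of $Q$ are
\[
\tau_Q(l):=\tr Q_l .
\]
Let $\cC(\Lambda)$ be the closure of $\{\tau_Q: Q\in M_N,\ N\ge2\}$ under pointwise convergence. It is compact and metrizable, and we call its elements \emph{loop functions}. Every $\tau\in\cC(\Lambda)$ is the limit of $\tau_{Q^N}$ for some $Q^N\in M_N$ defined for \emph{all} $N$. To see this, take direct sums of many copies of a good approximation and pad with an identity block.

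\subsection{Splittings, mergers and the kinetic energy}
A \emph{simple field} is a family $F=(F_e)_{e\in E^+}$ of finite formal sums $F_e=\sum_l c_{e,l}\,l$ over loops starting at $u(e)$, with $c_{e,l^{-1}}=-\overline{c_{e,l}}$. For $SO(N)$ the coefficients are required to be real. For $\tau\in\cC(\Lambda)$, define the splitting term and the merger term of $F$ as
\begin{align*}
\mathbb{S}_\tau(F)&:=\re\sum_{e,l}c_{e,l}\Bigl(\sum_{l=aeb}\tau(a)\tau(eb)-\sum_{l=ae^{-1}b}\tau(ae^{-1})\tau(b)\Bigr),\\
\mathbb{M}_\tau(F)&:=\sum_{e,l,l'}\overline{c_{e,l}}\,c_{e,l'}\,\tau(l^{-1}l').
\end{align*}
The inner sums in the first line run over the occurrences of $e$ and of $e^{-1}$ in $l$. These are the string operations of \cite{chatterjee}, performed at a marked edge. Define
\begin{equation}\label{phidef}
\Phi(\tau):=\sup_F\,\bigl(2\,\mathbb{S}_\tau(F)-\mathbb{M}_\tau(F)\bigr)\in[0,\infty].
\end{equation}
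This is the free Fisher information of \cite{v5, v6}, adapted to a graph. As a supremum of continuous functions, it is lower semicontinuous.

\subsection{The torus and the one-site lattice}
Fix the space dimension $d\ge2$. The physical case is $d=3$. For $L\ge3$ let $\tor_L=(\zz/L\zz)^d$, with nearest neighbor edges. Let $\bb$ be the graph with one vertex and $d$ edges $e_1,\dots,e_d$. Its plaquettes are the loops $e_\mu e_\nu e_\mu^{-1}e_\nu^{-1}$ with $\mu<\nu$. On either graph put
\[
V_\beta(\tau):=-\beta\sum_p\re\tau(p),
\]
where each plaquette is counted with one orientation.

A loop $l$ in $\bb$ has a winding vector $n(l)\in\zz^d$, whose $\mu$th entry is the number of occurrences of $e_\mu$ minus that of $e_\mu^{-1}$. Define the closed sets
\[
\cC_L:=\{\tau\in\cC(\bb):\tau(l)=0\text{ if }n(l)\notin L\zz^d\},\qquad
\cC_\infty:=\{\tau\in\cC(\bb):\tau(l)=0\text{ if }n(l)\ne0\}.
\]
Thus $\cC_\infty$ consists of the center-symmetric loop functions. It is the zero set of the continuous function
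\[
U(\tau):=\sum_{l:\,n(l)\ne0}(4d)^{-|l|}\,|\tau(l)|^2 ,
\]
where $|l|$ is the length of $l$. A loop in $\tor_L$ projects to a loop in $\bb$ if we record only the directions of its steps. The \emph{lift} of $\tau\in\cC(\bb)$ to $\tor_L$ is the composition of $\tau$ with this projection.

\section{Main result and corollaries}\label{results}
Give $M_N$ the bi-invariant metric defined by $\ip{\cdot,\cdot}$. Let $\Delta$ be its Laplacian and $\vol$ its Haar probability measure. For a continuous function $V:\cC(\Lambda)\to\mathbb{R}$, consider
\[
H:=-D^{-2}\Delta+V(\tau_Q)\quad\text{on }L^2(M_N),
\]
and let $\En_N(\Lambda,V)$ be its lowest eigenvalue. The normalized ground state $\psi$ is unique and positive. Hence it is gauge invariant, which means that it satisfies the Gauss law. We write $\ip{\cdot}_{\Lambda,V,N}$ for expectation under $\psi^2\,d\vol$. When $V=V_\beta$, the operator $H$ is the Kogut--Susskind Hamiltonian up to an additive constant and a factor of order $N^2$, and $\beta$ is proportional to the inverse square of the 't Hooft coupling. Weak coupling means large $\beta$.

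For $\tau\in\cC(\bb)$ let $\cE_\beta(\tau):=\frac14\Phi(\tau)+V_\beta(\tau)$, and define
\[
\en(\beta):=\min_{\tau\in\cC_\infty}\cE_\beta(\tau).
\]

\begin{thm}[Main result: 't Hooft limit and Eguchi--Kawai reduction]\label{main}
Let $d\ge2$ and $\beta\ge0$.
\begin{enumerate}[\upshape(a)]
\item As $N$ and $L$ tend to infinity in any manner, $L^{-d}\,\En_N(\tor_L,V_\beta)\to\en(\beta)$.
\item The center-stabilized one-site model has the same limit:
\[
\lim_{K\to\infty}\lim_{N\to\infty}\En_N(\bb,V_\beta+KU)=\en(\beta).
\]
\item For every odd $L\ge3$,
\[
\lim_{N\to\infty}L^{-d}\,\En_N(\tor_L,V_\beta)=\min_{\tau\in\cC_L}\cE_\beta(\tau).
\]
The lifts of the minimizers are exactly the translation invariant master fields of $(\tor_L,V_\beta)$. In particular, such master fields exist.
\end{enumerate}
\end{thm}

Here a \emph{master field} of $(\Lambda,V)$ is a loop function $\tau$ for which there are gauge invariant unit vectors $\psi_N$, of energy $\En_N(\Lambda,V)+o(1)$, such that $\tau_Q\to\tau$ in probability under $\psi_N^2\,d\vol$. Master fields on an arbitrary graph are described by the next theorem, which is one of the two ingredients of Theorem \ref{main}.

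\begin{thm}[Variational formula]\label{var}
Let $\Lambda$ be a finite graph, let $V$ be continuous on $\cC(\Lambda)$, and let $\cE=\frac14\Phi+V$. Then
\[
\lim_{N\to\infty}\En_N(\Lambda,V)=\min_{\cC(\Lambda)}\cE .
\]
The master fields are exactly the minimizers of $\cE$. Every weak limit point of the law of $\tau_Q$ in the ground state is supported on them.
\end{thm}

The minimum is over limits of matrix configurations. In general this is a smaller set than the one described by positivity constraints, since the Connes embedding problem has a negative answer \cite{mip}.

The function $\en$ is concave, so it is differentiable outside a countable set.

\begin{cor}[Plaquette expectations]\label{plaq}
Let $\beta>0$ be a point of differentiability of $\en$, and let $w(\beta)=-2\en'(\beta)/(d(d-1))$. Then for a plaquette $p$,
\[
\lim_{N,L\to\infty}\ip{\re\tr Q_p}_{\tor_L,V_\beta,N}=w(\beta),\qquad
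\lim_{K\to\infty}\limsup_{N\to\infty}\bigl|\ip{\re\tr Q_p}_{\bb,V_\beta+KU,N}-w(\beta)\bigr|=0 .
\]
\end{cor}

\begin{cor}[Convergence and factorization of Wilson loops]\label{factor}
Suppose that $\frac14\Phi+V$ has a unique minimizer $\tau$ on $\cC(\Lambda)$. Then for all loops $l_1,\dots,l_n$,
\[
\lim_{N\to\infty}\ip{\tr Q_{l_1}\cdots\tr Q_{l_n}}_{\Lambda,V,N}=\tau(l_1)\cdots\tau(l_n).
\]
If $\Lambda=\tor_L$ with $L$ odd and $V=V_\beta$ with $\beta\ge0$, then $\tau$ is the lift of the minimizer of $\cE_\beta$ on $\cC_L$. For any $\Lambda$ and any continuous $V_0$, the minimizer is unique for $V(\tau)=V_0(\tau)+\re\sum_lb_l\tau(l)$ when $b$ lies in a dense $G_\delta$ subset of $\ell^1$.
\end{cor}

The last corollary shows that the term $KU$ cannot be dropped. It is the Hamiltonian form of the prediction of \cite{bhn}.

\begin{cor}[Failure of the unstabilized reduction]\label{fail}
There are $c,C>0$, depending only on $d$, such that for $\beta\ge1$,
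\[
\en(\beta)\ge-\tbinom d2\beta+c\beta^{1/2},\qquad
\lim_{N\to\infty}\En_N(\bb,V_\beta)\le-\tbinom d2\beta+C\beta^{1/3}.
\]
Hence for large $\beta$ no master field of $(\bb,V_\beta)$ is center-symmetric.
\end{cor}

Section \ref{sketch} outlines the argument. Theorem \ref{var} is proved in Sections \ref{poly}--\ref{varsec}, and Theorem \ref{main} in Sections \ref{rp} and \ref{mainsec}. The corollaries are proved in Section \ref{corsec}. Section \ref{open} lists some open problems.

\section{Proof sketch}\label{sketch}
The kinetic energy of a wave function $\sqrt\rho$ is one quarter of the Fisher information of $\rho$. Integration by parts bounds this from below by $\Phi/4$ in the limit. This half of Theorem \ref{var} is a known argument \cite{bcg, jekelpi}.

For the other half, recall that Fisher information is the rate at which the heat flow produces entropy. Let $\chi(\sigma)$ be the exponential rate of the volume of the configurations whose Wilson loops are close to $\sigma$, as in \cite{v2}. We need a near-minimizer $\sigma$ of $\cE$ at which $\chi$ grows under the heat flow at rate at most $\Phi(\sigma)$. One cannot expect to obtain $\chi$ by integrating $\Phi$ along the flow, since the corresponding identity for Hermitian matrices is false \cite{jekel26, openai}. Instead we let $\sigma$ maximize $\chi-M\cE$ for a large $M$, and vary it in two ways. The heat flow bounds the growth rate of $\chi$ by that of $M\cE$. Along the flow of a polynomial vector field, the change in $\chi$ is an explicit Jacobian. Maximality gives just enough regularity to compare the two variations, and the terms containing $M$ cancel.

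The closest earlier results assume the regularity that we have to produce. Convergence of Fisher information and of matrix control problems is known under convexity \cite{gjnp, jekel18}. Diffusions have been used to construct matrix approximations when the drift is analytic or Lipschitz \cite{dabrowski, shl}.

Given Theorem \ref{var}, it is a matter of algebra to identify translation invariant loop functions on $\tor_L$ with $\cC_L$, in a way that preserves the energy per site. This is the correspondence of \cite{ek, kuy}. It remains to find a translation invariant minimizer. Averaging is not available, because the splitting term is quadratic in $\tau$. We use reflection positivity \cite{os}. If a reflection positive measure contains a Gaussian coupling between some matrices and their mirror images, then traces of words in these matrices are reflection symmetric up to $O(1/N)$. This is a nonlinear relative of the infrared bound of \cite{fss}. The plaquette action couples only the links next to the mirror. We therefore multiply $\psi^2$ by a weak, translation invariant weight made of long rectangles, which couples the links at every depth. As in \cite{fils}, the long-range coupling stays reflection positive because it comes from auxiliary Gaussian fields. On an odd torus, the reflections obtained in this way generate all translations.

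\section{Polynomial functions and fields}\label{poly}
Until Section \ref{rp}, the graph $\Lambda$ is fixed and $\cC=\cC(\Lambda)$. Let $(T_a)$ be an orthonormal basis of $\fg_N$. For $\alpha=(e,a)$, let $\partial_\alpha$ be the derivative at $s=0$ along $Q_e\mapsto e^{sT_a}Q_e$. Then $\Delta=\sum\partial_\alpha^2$, and each $\partial_\alpha$ commutes with $\Delta$. We identify a map $F:M_N\to\fg_N^{E^+}$ with the vector field $\partial_F=\sum F_\alpha\partial_\alpha$, where $F_{(e,a)}=\ip{T_a,F_e}$. Put
\[
\cL:=\frac1D\Delta,\qquad P_t:=e^{t\cL},\qquad \delta F:=\frac1D\sum_\alpha\partial_\alpha F_\alpha,\qquad
\Gamma(F,G):=\frac1D\sum_\alpha\ip{\partial_\alpha F,\partial_\alpha G},
\]
and $\Gamma(F)=\Gamma(F,F)$. The operators $\cL$ and $P_t$ act on fields coordinatewise. They commute with $\partial_\alpha$ and $\delta$, and $\delta\nabla=\cL$.

A \emph{scalar monomial} is a product $\tr Q_{l_1}\cdots\tr Q_{l_k}$. A \emph{matrix monomial} is such a product times $Q_{l_0}$. The degree is the total length of the loops. A \emph{polynomial function} is a sequence, indexed by $N$, of linear combinations of a fixed finite list of scalar monomials, with coefficients that converge as $N\to\infty$. For $SO(N)$ the coefficients are real. A \emph{polynomial field} is defined in the same way, where now $F_e$ takes values in $\fg_N$ and is a combination of matrix monomials with $l_0$ starting at $u(e)$. For a polynomial function $f$ and $\tau\in\cC$, let
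\[
\tau[f]:=\lim_{N\to\infty}f(Q^N)\qquad\text{for any }Q^N\in M_N\text{ with }\tau_{Q^N}\to\tau .
\]
This is continuous in $\tau$, and $f(Q)-\tau_Q[f]\to0$ uniformly on $M_N$. Define
\[
J(\tau,F):=\tau\bigl[2\delta F-|F|^2\bigr].
\]
The first part of the next lemma is the usual calculus of trace polynomials \cite{cebron, dhk}.

\begin{lmm}\label{calc}
Let $f$ be a real polynomial function and let $F,G$ be polynomial fields. Then $\ip{F,G}$, $\partial_Ff$, $\delta F$, $\Gamma(F,G)$, $\cL f$ and $P_tf$ are polynomial functions. Also $\nabla f$, $\partial_GF$, $\cL F$, $P_tF$ and the field with coordinates $\ip{G,\partial_\alpha F}$ are polynomial fields. Moreover, $\Phi(\tau)$ is the supremum of $J(\tau,F)$ over polynomial fields.
\end{lmm}
\begin{proof}
The derivative $\partial_{(e,a)}$ replaces one $Q_e$ by $T_aQ_e$, or one $Q_e^{-1}$ by $-Q_e^{-1}T_a$. The standard bases give
\begin{equation}\label{sumrule}
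\frac1D\sum_aT_aAT_a=-\tr A+R(A),\qquad \sum_aT_a\tr(T_aA)=-\Pi(A).
\end{equation}
For $U(N)$, $R(A)=0$ and $\Pi(A)=A$. For $SU(N)$, $R(A)=(A-\tr A)/(N^2-1)$ and $\Pi(A)=A-\tr A$. For $SO(N)$, $R(A)=(A^T-\tr A)/(N-1)$ and $\Pi(A)=(A-A^T)/2$, and $Q_l^T=Q_{l^{-1}}$. These formulas prove the closure properties, except for $P_t$. They also show that $\cL$ acts on the monomials of degree at most $k$ by a finite matrix that converges as $N\to\infty$. Exponentiating this matrix handles $P_t$.

Let $F$ be a polynomial field. Replacing $F_e$ by $(F_e-F_e^*)/2$ does not change its values. After doing so, replace each coefficient by its limit and each trace by its value at $\tau$. The result is a simple field $F^\tau$ with $\tau[|F|^2]=\mathbb{M}_\tau(F^\tau)$. In $\delta F=-D^{-1}\sum\tr(T_a\partial_{(e,a)}F_e)$, the terms where the derivative falls on a trace are $O(1/D)$ by the second formula in \eqref{sumrule}. The first formula then gives $\tau[\delta F]=\mathbb{S}_\tau(F^\tau)$. Conversely, a simple field defines a polynomial field by $l\mapsto Q_l$, after subtracting the trace in the case of $SU(N)$. This subtraction does not change $\delta F$ and does not increase $|F|$. So the two suprema agree.
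\end{proof}

Let $\cH_\tau$ be the real Hilbert space obtained from the polynomial fields and the form $\ip{F,G}_\tau:=\tau[\ip{F,G}]$. If $\Phi(\tau)<\infty$, then $F\mapsto\tau[\delta F]$ is a bounded functional on $\cH_\tau$. Hence there is $\xi\in\cH_\tau$, called the \emph{score} of $\tau$, such that
\begin{equation}\label{score}
\tau[\delta F]=\ip{\xi,F}_\tau,\qquad \Phi(\tau)=\|\xi\|_\tau^2,\qquad J(\tau,F)=\Phi(\tau)-\|F-\xi\|^2_\tau .
\end{equation}

For a probability density $\rho$ on $M_N$, let
\[
I(\rho):=4D^{-2}\int|\nabla\sqrt\rho|^2,\qquad h(\rho):=-D^{-1}\int\rho\log\rho\le0 .
\]
The energy of $\sqrt\rho$ is $\frac14I(\rho)+\ee_\rho V(\tau_Q)$.

\begin{lmm}\label{lower}
If the law of $\tau_Q$ under $\rho_N$ converges weakly to $\pi$ along a subsequence, then $\liminf I(\rho_N)\ge\int\Phi\,d\pi$ along that subsequence.
\end{lmm}
\begin{proof}
Integration by parts gives $\ee_\rho\,\delta F=-2D^{-1}\int\sqrt\rho\,\ip{\nabla\sqrt\rho,F}$. Therefore
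\begin{equation}\label{ibp}
I(\rho)\ge\ee_\rho\bigl(2\delta F-|F|^2\bigr),
\end{equation}
and $\liminf I(\rho_N)\ge\int J(\tau,F)\,d\pi(\tau)$ for every polynomial field $F$. Choose $F_1=0,F_2,\dots$ such that $\Phi=\sup_iJ(\cdot,F_i)$, for instance by using rational coefficients. Fix $k$, and partition $\cC$ into Borel sets $A_1,\dots,A_k$ such that $J(\cdot,F_i)=\max_{j\le k}J(\cdot,F_j)$ on $A_i$. For real polynomial functions $f_i$ we have $\delta(f_iF_i)=f_i\delta F_i+O(1/D)$. Thus
\[
J\Bigl(\tau,\sum_if_iF_i\Bigr)=2\sum_i\tau[f_i]\,\tau[\delta F_i]-\sum_{i,j}\tau[f_i]\,\tau[f_j]\,\ip{F_i,F_j}_\tau .
\]
By the Stone--Weierstrass theorem we may let $\tau[f_i]$ tend to $1_{A_i}$ in $L^2(\pi)$. This gives the lower bound $\int\max_{j\le k}J(\tau,F_j)\,d\pi$. Now let $k\to\infty$.
\end{proof}

\section{Heat flow and entropy}\label{heat}
We write $\rho_N\rightsquigarrow\tau$ if $\tau_Q\to\tau$ in probability under $\rho_N$. For $\tau\in\cC$ define $\tau_t(l):=\tau[P_t\tr Q_l]$. For a real polynomial function $f$,
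\[
P_tf^2-(P_tf)^2=\frac2D\int_0^tP_s|\nabla P_{t-s}f|^2\,ds=O(1/D).
\]
So $\rho_N\rightsquigarrow\tau$ implies $P_t\rho_N\rightsquigarrow\tau_t$, also when the $\rho_N$ are point masses. It follows that $\tau_t\in\cC$ and
\begin{equation}\label{heatexp}
\tau_t[f]=\tau[P_tf]=\tau[f]+t\,\tau[\cL f]+O(t^2).
\end{equation}

\begin{lmm}\label{heatlmm}
For every $\tau\in\cC$, $t>0$ and polynomial field $F$,
\[
J(\tau_t,F)+2t\,\tau[\Gamma(P_tF)]\le J(\tau,P_tF).
\]
In particular, $\Phi(\tau_t)\le\Phi(\tau)$.
\end{lmm}
\begin{proof}
Since $P_s$ commutes with $\partial_\alpha$, Jensen's inequality gives
\[
P_t|F|^2-|P_tF|^2=2\int_0^tP_s\Gamma(P_{t-s}F)\,ds\ge2t\,\Gamma(P_tF).
\]
Combine this with $P_t\delta F=\delta P_tF$ and apply $\tau[\cdot]$.
\end{proof}

We have $\frac{d}{dt}h(P_t\rho)=I(P_t\rho)$. The right side is nonincreasing in $t$, by the same commutation and the convexity of $|v|^2/x$. Hence
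\begin{equation}\label{debruijn}
0\le t\,I(P_t\rho)\le h(P_t\rho)-h(\rho).
\end{equation}
Fix an infinite set $\mathcal N$ of integers, and define
\[
\chi(\tau):=\inf_O\ \limsup_{N\in\mathcal N}\ \frac1D\log\vol\{Q\in M_N:\tau_Q\in O\}\in[-\infty,0],
\]
where $O$ runs over the open neighborhoods of $\tau$. This function is upper semicontinuous.

\begin{lmm}\label{chi}
\begin{enumerate}[\upshape(a)]
\item If $\rho_N\rightsquigarrow\tau$ along a subsequence of $\mathcal N$, then $\limsup h(\rho_N)\le\chi(\tau)$.
\item If $\chi(\tau)>-\infty$, there are bounded densities with $\rho_N\rightsquigarrow\tau$ and $h(\rho_N)\to\chi(\tau)$ along a subsequence of $\mathcal N$.
\item For all $\tau\in\cC$ and $t>0$, $\chi(\tau_t)\ge-\pi^2m/t$.
\end{enumerate}
\end{lmm}
\begin{proof}
For (a), let $A=\{\tau_Q\in O\}$. Jensen's inequality on $A$ and on its complement gives $Dh(\rho_N)\le\log2+\rho_N(A)\log\vol(A)$, and $\rho_N(A)\to1$. For (b), take uniform densities on such sets, with $O$ shrinking slowly along a suitable subsequence.

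For (c) we recall the proof of the logarithmic Harnack inequality \cite{bgl}. The diameter of $M_N$ is at most $2\pi\sqrt m$. Let $f$ be the heat kernel at time $t$ started from $Q$, and let $\gamma:[0,t]\to M_N$ be a minimizing geodesic from $Q'$ to $Q$. With $g_s=\log P_{t-s}f$,
\[
\frac{d}{ds}(P_sg_s)(\gamma_s)=-\frac1DP_s|\nabla g_s|^2+\ip{P_s\nabla g_s,\dot\gamma_s}\le\frac D4|\dot\gamma_s|^2 .
\]
Hence $\int f\log f\le\log P_tf(Q')+D\pi^2m/t$. Averaging over $Q'$ and using Jensen's inequality gives $h(f)\ge-\pi^2m/t$. Now take $Q=Q^N$ with $\tau_{Q^N}\to\tau$, and apply (a).
\end{proof}

\section{Transport by polynomial fields}\label{transport}
Fix $\sigma\in\cC$ with $\chi(\sigma)>-\infty$ and $\Phi(\sigma)<\infty$, and let $\xi$ be its score. Fix a polynomial field $F$. We have $|\partial_GF|\le C|G|$ pointwise, uniformly in $N$. So $G\mapsto\partial_GF$ extends to a bounded operator $B_F$ on $\cH_\sigma$. Put
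\[
q(F):=\ip{\xi,\nabla\delta F}_\sigma-\ip{\xi,B_F\xi}_\sigma .
\]

\begin{lmm}\label{flow}
For small real $s$ of either sign, there are $\sigma^s\in\cC$ such that for every real polynomial function $f$,
\begin{align}
\sigma^s[f]&=\sigma[f]+s\ip{\nabla f,F}_\sigma+O(s^2),\label{fl1}\\
\chi(\sigma^s)&\ge\chi(\sigma)+s\ip{\xi,F}_\sigma-O(s^2),\label{fl2}\\
\Phi(\sigma^s)&\le\Phi(\sigma)+2s\,q(F)+O(s^2).\label{fl3}
\end{align}
\end{lmm}
\begin{proof}
Let $\varphi_s$ be the flow of $\partial_F$ on $M_N$. Write $\|\cdot\|_1$ for the supremum over $N$ of the sum of the absolute values of all coefficients. Choose $k,c\ge1$ that bound the degree of $F$ and $\|F\|_1$. The Lie bracket with a polynomial field $G$ is the polynomial field
\[
\operatorname{ad}G=\partial_FG-\partial_GF-(F_eG_e-G_eF_e)_{e}.
\]
On objects of degree $n$, both $\partial_F$ and $\operatorname{ad}$ raise the degree by at most $k$ and multiply $\|\cdot\|_1$ by at most $c(n+k+2)$. Since $\prod_{i\le j}(n+ik+2)\le C_n(2k)^jj!$, we get
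\begin{equation}\label{lie}
\|\partial_F^jf\|_1\le C_f(2ck)^jj!,\qquad\|\operatorname{ad}^jG\|_1\le C_G(2ck)^jj!.
\end{equation}
Take $|s|<1/(2ck)$. Note that this range does not depend on $f$ or $G$.

By Taylor's theorem and \eqref{lie}, the series $\sum_js^j\partial_F^jf/j!$ converges to $f\circ\varphi_s$, uniformly in $Q$ and $N$. So if $\tau_{Q^N}\to\sigma$, then $\tau_{\varphi_sQ^N}$ converges to some $\sigma^s\in\cC$ that depends only on $\sigma$, and \eqref{fl1} holds.

The logarithm of the Jacobian of $\varphi_s$, divided by $D$, is
\[
j_s=\int_0^s\delta F\circ\varphi_r\,dr=s\,\delta F+O(s^2).
\]
Pushing a density $\rho$ forward by $\varphi_s$ adds $\ee_\rho j_s$ to $h(\rho)$. Now \eqref{fl2} follows from parts (a) and (b) of Lemma \ref{chi}.

For \eqref{fl3}, let $A_s$ be the differential of $\varphi_s$ in the frame $(\partial_\alpha)$. It solves $\dot A_s=B(\varphi_sQ)A_s$, where $B(Q)X=\partial_XF+(F_eX_e-X_eF_e)_e$. Both $B$ and $\partial_FB$ are finite sums, with bounded coefficients, of maps of the forms $X\mapsto Q_aX_eQ_b$ and $X\mapsto\tr(Q_aX_e)Q_b$. Thus $A_s=1+sB+O(s^2)$ in operator norm. Since $\nabla\delta F$ is a polynomial field, it follows that $\nabla j_s=s\nabla\delta F+O(s^2)$. These errors are uniform in $Q$ and $N$.

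Let $G$ be a polynomial field, and let $G_s=A_s^{-1}(G\circ\varphi_s)$ be its pullback. The change of variables formula for the divergence is
\begin{equation}\label{divrule}
(\delta G)\circ\varphi_s=\delta G_s+\ip{G_s,\nabla j_s}.
\end{equation}
The commutator part of $B$ is antisymmetric. Therefore, with $C$ depending only on $F$,
\begin{equation}\label{pull}
(2\delta G-|G|^2)\circ\varphi_s\le2\delta G_s-|G_s|^2+2s\ip{G_s,\nabla\delta F}-2s\ip{G_s,\partial_{G_s}F}+Cs^2(1+|G_s|^2).
\end{equation}
The $j$th derivative of $G_s$ in $s$ is the pullback of $\operatorname{ad}^jG$. A polynomial field $K$ of degree $n$ satisfies $|K|\le\|K\|_1$ and $|\delta K|\le Cn\|K\|_1$. By Taylor's theorem, \eqref{lie} and \eqref{divrule}, the polynomial fields $\sum_{j<i}s^j\operatorname{ad}^jG/j!$ and their divergences converge to $G_s$ and $\delta G_s$ as $i\to\infty$, uniformly in $Q$ and $N$. Evaluating \eqref{pull} at $Q^N$ with $\tau_{Q^N}\to\sigma$, we obtain
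\[
J(\sigma^s,G)\le Cs^2+\sup_{K\in\cH_\sigma}\Bigl(2\ip{\xi+s\nabla\delta F,K}_\sigma-\ip{K,(1+sB_F+sB_F^*-Cs^2)K}_\sigma\Bigr).
\]
The right side does not depend on $G$. For small $s$ it equals $\|\xi\|_\sigma^2+2s\,q(F)+O(s^2)$.
\end{proof}

\begin{lmm}\label{qlmm}
If polynomial fields $G_n$ converge to $\xi$ in $\cH_\sigma$, then $\sigma[\Gamma(G_n,F)]\to-q(F)$.
\end{lmm}
\begin{proof}
Let $K$ be the field with coordinates $\ip{G_n,\partial_\alpha F}$. Then $\ip{K,X}=\ip{G_n,\partial_XF}$ for every $X$, and $\delta K=\Gamma(G_n,F)+\ip{G_n,\cL F}$. By \eqref{score},
\[
\ip{G_n,B_F\xi}_\sigma=\ip{K,\xi}_\sigma=\sigma[\Gamma(G_n,F)]+\ip{G_n,\cL F}_\sigma .
\]
Also $\ip{\xi,\cL F}_\sigma=\sigma[\delta\cL F]=\sigma[\cL\delta F]=\ip{\xi,\nabla\delta F}_\sigma$. Now let $n\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{var} (Variational formula)}\label{varsec}
Write $\En_N=\En_N(\Lambda,V)$. Lemma \ref{lower}, applied to the ground states, gives $\liminf\En_N\ge\min\cE$. Since $\En_N\le\max V$, the minimum is finite.

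We now prove $\limsup\En_N\le\min\cE$. Both sides are $1$-Lipschitz in $V$ for the supremum norm, so we may assume that $V$ is a real polynomial in the variables $\tau(l)$. Put $W=4V$. Choose the set $\mathcal N$ in the definition of $\chi$ so that $\En_N$ tends to its upper limit $\overline\En$ along $\mathcal N$.

Let $\tau$ minimize $\cE$, and fix $M,t_0>0$. The function $\chi-M(\Phi+W)$ is upper semicontinuous. It is finite at $\tau_{t_0}$ by Lemmas \ref{heatlmm} and \ref{chi}(c). Let $\sigma$ be a maximizer. Then $\chi(\sigma)$ and $\Phi(\sigma)$ are finite, and comparison with $\tau_{t_0}$ gives
\begin{equation}\label{near}
\Phi(\sigma)+W(\sigma)\le\Phi(\tau)+W(\tau_{t_0})+\frac{\pi^2m}{Mt_0}.
\end{equation}
Let $\xi$ be the score of $\sigma$.

\emph{Variation by the heat flow.} Take $\rho_N\rightsquigarrow\sigma$ as in Lemma \ref{chi}(b). By \eqref{debruijn} and Lemma \ref{chi}(a),
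\[
0\le t\limsup I(P_t\rho_N)\le\chi(\sigma_t)-\chi(\sigma).
\]
Using $\sqrt{P_t\rho_N}$ as a trial state, we get
\begin{equation}\label{trial}
4\overline\En\le\frac{\chi(\sigma_t)-\chi(\sigma)}t+W(\sigma_t).
\end{equation}
Since $\sigma[\cL W]=\ip{\xi,\nabla W}_\sigma$, the maximality of $\sigma$ and \eqref{heatexp} give
\begin{equation}\label{heatvar}
0\le\frac{\chi(\sigma_t)-\chi(\sigma)}t\le M\Bigl(\ip{\xi,\nabla W}_\sigma-\frac{\Phi(\sigma)-\Phi(\sigma_t)}t+O(t)\Bigr).
\end{equation}
So the nonnegative ratio $(\Phi(\sigma)-\Phi(\sigma_t))/t$ stays bounded as $t\to0$. Choose $t_n\to0$ along which it converges, and call the limit $2R$.

Choose polynomial fields $G_n$ with $J(\sigma_{t_n},G_n)\ge\Phi(\sigma_{t_n})-t_n^2$, and put $F_n=P_{t_n}G_n$. By Lemma \ref{heatlmm} and \eqref{score},
\[
\|F_n-\xi\|_\sigma^2+2t_n\,\sigma[\Gamma(F_n)]\le\Phi(\sigma)-\Phi(\sigma_{t_n})+t_n^2 .
\]
Thus $F_n\to\xi$ and $\limsup\sigma[\Gamma(F_n)]\le R$. Lemma \ref{qlmm} and the Cauchy--Schwarz inequality now give
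\begin{equation}\label{qbound}
|q(F)|\le\bigl(R\,\sigma[\Gamma(F)]\bigr)^{1/2}\quad\text{for every polynomial field }F.
\end{equation}

\emph{Variation by transport.} Compare $\sigma$ with the points $\sigma^s$ of Lemma \ref{flow}, for both signs of $s$. Maximality gives
\[
\ip{\xi,F}_\sigma=M\bigl(\ip{\nabla W,F}_\sigma+2q(F)\bigr).
\]
Take $F=F_n$, use \eqref{qbound}, and let $n\to\infty$. The result is
\begin{equation}\label{key}
M\bigl(\ip{\xi,\nabla W}_\sigma-2R\bigr)\le\Phi(\sigma).
\end{equation}

\emph{Conclusion.} The left side of \eqref{key} is the limit along $t_n$ of the right side of \eqref{heatvar}. Hence \eqref{trial} gives $4\overline\En\le\Phi(\sigma)+W(\sigma)$. Insert \eqref{near}, let $M\to\infty$, and then let $t_0\to0$. This proves $\overline\En\le\cE(\tau)$, and so $\En_N\to\min\cE$.

Consider states of energy $\En_N+o(1)$. By Lemma \ref{lower}, any limit $\pi$ of the laws of $\tau_Q$ satisfies $\int\cE\,d\pi\le\min\cE$, so it is supported on minimizers. This covers the ground states, and it shows that master fields are minimizers. Conversely, let $\tau$ be a minimizer and put $V'=V+\operatorname{dist}(\cdot,\tau)$, for some metric on $\cC$. Then $\tau$ is the unique minimizer of $\frac14\Phi+V'$, and the minimum is unchanged. So the ground states for $V'$ concentrate at $\tau$, and their energies for $V$ are $\En_N+o(1)$. \qed

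\section{Reflection positivity and translation invariance}\label{rp}
In this section $\beta\ge0$, $L=2r+1\ge3$ and $\Lambda=\tor_L$. We write $\psi$ for the ground state with potential $V_\beta$ and $\En_N$ for its energy. The goal is the following result.

\begin{prop}\label{invariant}
The functional $\frac14\Phi+V_\beta$ has a translation invariant minimizer on $\cC(\tor_L)$.
\end{prop}

\subsection{Reflections}
Fix a direction $\mu$. Write a vertex as $(k,u)$, where the \emph{layer} $k\in\{-r,\dots,r\}$ is its $\mu$th coordinate and $u$ lists the others. Let $\theta(k,u)=(-k,u)$. This reflection fixes layer $0$ and reverses the \emph{crossing edges}, which go from $(r,u)$ to $(-r,u)$.

Write the matrix on a crossing edge as $h_uh_u'^{-1}$. This has Haar distribution if $h_u$ and $h_u'$ are independent Haar matrices. Let $\zeta$ denote the matrices in layer $0$. Let $z$ consist of the $h_u$ and of the remaining matrices on edges within layers $0,\dots,r$. Let $z'$ consist of the $h_u'$ and of the matrices on the mirror images of these edges. A function of $Q$ becomes a function of $(z,\zeta,z')$, and $\theta$ exchanges $z$ and $z'$. We call a continuous function \emph{reflection positive} if, for each $\zeta$, it is a real positive semidefinite kernel in $(z,z')$. This class is closed under sums, products and exponentiation. It is also closed under $L^2$ limits, when the limit is continuous.

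For $0\le k\le r$, let $R_{k,u}$ be the product of the matrices along the straight path from $(k,u)$ up to $(r,u)$, times $h_u$. Put $R_u=R_{0,u}$. For a transverse edge $e=(u,v)$ and $1\le k\le r$, let
\[
X_{e,k}:=R_{k,u}^{-1}\,Q_{((k,u),(k,v))}\,R_{k,v}.
\]
Primes will denote the same functions of $z'$. Apply the gauge transformation given by $R_{k,u}$ at $(k,u)$ and $R'_{k,u}$ at $(-k,u)$, for $k\ge1$. The transverse matrices become $X_{e,k}$, $X'_{e,k}$ and $\zeta$. The edges leaving layer $0$ carry $R_u$ and $R_u'$, and all other edges in direction $\mu$ carry the identity. So for each loop $l$ there is a word $w$ such that
\begin{equation}\label{word}
\tr Q_l=\tr w(X,R,\zeta,X',R'),\qquad\tr Q_{\theta l}=\tr w(X',R',\zeta,X,R).
\end{equation}

The next lemma is a version of a standard fact; compare \cite{kls, os}.

\begin{lmm}\label{psirp}
The ground state $\psi$ is reflection positive.
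\end{lmm}
\begin{proof}
We can write $-V_\beta=f_0(\zeta)+f(z,\zeta)+f(z',\zeta)+\beta\sum_e\ip{X_{e,r},X'_{e,r}}$. So $e^{-tV_\beta}$ is reflection positive for $t\ge0$. In the new variables, the heat semigroup runs $h_u$ and $h_u'$ at half speed and the other matrices at full speed. It acts by the same operator on $z$ and on $z'$, and by a positive kernel on $\zeta$. Hence it preserves reflection positivity. By the Trotter formula, $e^{-tH}1$ is reflection positive. After normalization it converges to $\psi$ as $t\to\infty$.
\end{proof}

\subsection{A weak tilt of the ground state}
A \emph{line} is a straight closed path that winds once around the torus. A \emph{strip} consists of two adjacent parallel lines and the $L$ edges joining them, which we call rungs. For a given strip, let $g_k$ and $\tilde g_k$, $k\in\zz/L\zz$, be the matrices from position $k$ to $k+1$ on the two lines. Let $b=(b_k)$ be the matrices on the rungs, oriented from the first line to the second. On $L$-tuples of complex $N\times N$ matrices, viewed as a real Euclidean space, define the orthogonal map
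\[
(\cT Y)_k:=g_kY_{k+1}\tilde g_k^{-1}.
\]
For $0<\kappa\le\ep<1/4$, put
\begin{equation}\label{omega}
\omega_\kappa:=\int\exp\Bigl(-\frac{N^2}2\ip{Y,(1-\kappa(\cT+\cT^{-1}))Y}+\ep N^2\ip{Y,b}\Bigr)\,dY .
\end{equation}
Gaussian integration gives
\begin{equation}\label{series}
\log\omega_\kappa=\text{const}+\frac{\ep^2N^2}2\sum_{n\ge0}\kappa^n\ip{b,(\cT+\cT^{-1})^nb}+\frac12\sum_{n\ge1}\frac{\kappa^n}n\Tr(\cT+\cT^{-1})^n .
\end{equation}
Let $A_{k,j}$ and $\tilde A_{k,j}$ be the products along the two lines over $j\in\zz$ steps from position $k$. Then
\begin{equation}\label{terms}
\ip{b,\cT^jb}=\sum_k\re\tr\bigl(b_k^{-1}A_{k,j}b_{k+j}\tilde A_{k,j}^{-1}\bigr),\qquad
\Tr\cT^j=2N^2\,1_{\{L\mid j\}}\sum_k\re\bigl(\tr A_{k,j}\,\overline{\tr\tilde A_{k,j}}\bigr).
\end{equation}
In particular, $\omega_\kappa$ is gauge invariant and does not depend on how the strip is oriented. With $\kappa_i=\ep/i$, define
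\[
\omega:=\prod_{\text{lines }l}e^{\ep N^2\re\tr Q_l}\prod_{\text{strips}}\ \prod_{i=1}^r\omega_{\kappa_i},\qquad
\rho_N:=\frac{\psi^2\omega}{\int\psi^2\omega}.
\]
The products run over unoriented lines and strips in all directions. Thus $\rho_N$ is invariant under all symmetries of the torus.

\begin{lmm}\label{cost}
The energy of $\sqrt{\rho_N}$ is at most $\En_N+C\ep^2$, where $C$ depends only on $d$ and $L$.
\end{lmm}
\begin{proof}
For smooth $\phi$, we have $\int\phi\psi\,(H-\En_N)(\phi\psi)=D^{-2}\int|\nabla\phi|^2\psi^2$. So the excess energy is $\frac14D^{-2}\,\ee_{\rho_N}|\nabla\log\omega|^2$. The real and imaginary parts of a normalized Wilson loop of length $n$ have gradients of norm at most $n$. Hence \eqref{series} and \eqref{terms} give $|\nabla\log\omega|\le C\ep N^2$. Finally, $N^2\le4D$.
\end{proof}

\subsection{Wilson loops and their mirror images}
For a polynomial $P(x,x')$, let $\partial_2^kP$ be the tensor of its $k$th derivatives in the second argument.

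\begin{lmm}\label{fock}
Let $\gamma>0$, and let $P(x,x')$ be a real polynomial in two variables from a Euclidean space. Then the kernel
\[
e^{\gamma\ip{x,x'}}\sum_{k\ge0}\frac1{\gamma^kk!}\ip{(\partial_2^kP)(x,x'),(\partial_2^kP)(x',x)}
\]
is positive semidefinite.
\end{lmm}
\begin{proof}
The kernel $e^{\gamma\ip{x+y,x'+y'}}$ is positive semidefinite in the pairs $(x,y)$ and $(x',y')$. Apply $P(x,\gamma^{-1}\partial_y)$ and $P(x',\gamma^{-1}\partial_{y'})$, and set $y=y'=0$. Derivatives are limits of finite differences, so the result is positive semidefinite. The first operator multiplies the kernel by $P(x,x'+y')$. Moving the exponential past the second operator turns it into $P(x',x+\gamma^{-1}\partial_{y'})$, acting on $P(x,x'+y')$. Taylor expansion gives the stated formula.
\end{proof}

\begin{lmm}\label{mirror}
For every loop $l$, we have $\ee_{\rho_N}|\tr Q_l-\tr Q_{\theta l}|^2\le CN^{-2}$, where $C$ depends only on $l$, $\ep$, $d$ and $L$.
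\end{lmm}
\begin{proof}
We first sort the factors of $\omega$.

Consider the lines and strips that are not parallel to $\mu$. Those without crossing edges together contribute a factor $f_0(\zeta)f(z,\zeta)f(z',\zeta)$ with $f_0>0$. If the rungs of a strip are crossing edges, use the gauge of \eqref{word}. There $b_k=1$, the matrix $A_{k,j}$ is a function of $z$, and $\tilde A_{k,j}=A'_{k,j}$. Both expressions in \eqref{terms} are then positive semidefinite kernels, and they enter \eqref{series} with nonnegative coefficients. So all these factors are reflection positive.

The line parallel to $\mu$ through $u$ contributes $\exp(\ep N^2\ip{R_u,R_u'})$.

Now consider the strip parallel to $\mu$ over the transverse edge $e=(u,v)$, and its factor with $\kappa=\kappa_i$. In \eqref{omega}, keep the matrix in layer $0$ as an additional random variable, called $Y_{e,i}$, and integrate out the other $2r$. In the gauge of \eqref{word}, these form an open chain with trivial transport, on the layers $1,\dots,r,-r,\dots,-1$. The sources are
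\[
\ep X_{e,k}+1_{\{k=1\}}\,\kappa_iR_u^*Y_{e,i}R_v\qquad(1\le k\le r)
\]
and their primed versions. The quadratic form is given by the $2r\times2r$ tridiagonal matrix with $1$ on the diagonal and $-\kappa_i$ next to it. Define $a_{i,0}=0$, $a_{i,1}=1$ and $a_{i,k+1}=\kappa_i^{-1}a_{i,k}-a_{i,k-1}$. The entry of the inverse matrix between the layers $j$ and $-k$ is $\gamma_ia_{i,j}a_{i,k}$, where $\gamma_i=(\kappa_ia_{i,2r+1})^{-1}>0$. So the integral is a product of a positive function of $(\zeta,Y)$, a function of $(z,Y)$, the same function of $(z',Y)$, and
\[
\exp\bigl(\gamma_iN^2\ip{Z_{e,i},Z'_{e,i}}\bigr),\qquad Z_{e,i}:=\ep\sum_{k=1}^ra_{i,k}X_{e,k}+\kappa_iR_u^*Y_{e,i}R_v .
\]

Let $x$ be the tuple of all the matrices $\sqrt{\gamma_i}Z_{e,i}$ and $\sqrt\ep R_u$. By the above and Lemma \ref{psirp}, the conditional density of $(z,z')$ given $(\zeta,Y)$ has the form
\begin{equation}\label{cond}
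K(z,z')\,e^{N^2\ip{x,x'}},\qquad K\text{ positive semidefinite}.
\end{equation}

Note that $a_{i,k}$ is a monic polynomial of degree $k-1$ in $\kappa_i^{-1}$. Since the $\kappa_i$ are distinct, the matrix $(a_{i,k})_{1\le i,k\le r}$ is invertible. Hence each $X_{e,k}$ is a noncommutative polynomial in $x$, $Y$ and their adjoints, with coefficients independent of $N$. By \eqref{word}, for fixed $(\zeta,Y)$, the real part of $\tr Q_l-\tr Q_{\theta l}$ is a real polynomial $P(x,x')$ with
\[
P(x',x)=-P(x,x').
\]
The same is true of the imaginary part. Multiply $K$ by the kernel of Lemma \ref{fock} with $\gamma=N^2$. The product is positive semidefinite, so its integral over $(z,z')$ is nonnegative. The term with $k=0$ in the sum is $-P^2$. By \eqref{cond},
\begin{equation}\label{dom}
\ee P^2\le\sum_{k\ge1}\frac1{N^{2k}k!}\,\ee\bigl(|(\partial_2^kP)(x,x')|\,|(\partial_2^kP)(x',x)|\bigr).
\end{equation}

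The sum is finite. A $k$th derivative of $P$ is a combination of boundedly many real and imaginary parts of terms $\tr(B_1M_1\cdots B_kM_k)$. Here the $B_j$ are the directions of differentiation or their adjoints, and the $M_j$ are words in $x,x',\zeta,Y$ and their adjoints. Let each $B_j$ run over the orthonormal basis $\sqrt NE_{ab},\,i\sqrt NE_{ab}$ built from the matrix units. Then
\[
\sum_{B_1,\dots,B_k}|\tr(B_1M_1\cdots B_kM_k)|^2=2^kN^{2k-2}\,|M_1|^2\cdots|M_k|^2 .
\]
Given $Q$, the matrix $Y_{e,i}$ is Gaussian. Its mean has operator norm at most $2\ep$, and its covariance is at most $2N^{-2}$ with respect to $\ip{\cdot,\cdot}$. By comparison with a Ginibre matrix, all moments of its operator norm are bounded uniformly in $N$. The same then holds for the $M_j$. So each term in \eqref{dom} is $O(N^{-2})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{invariant}]
Since $L$ is odd, every reflection $k\mapsto c-k$ fixes a layer. By the symmetry of $\rho_N$, Lemma \ref{mirror} applies to all these reflections, in every direction. They generate the translations. So for fixed $\ep$, any limit $\pi$ of the laws of $\tau_Q$ under $\rho_N$ is supported on translation invariant loop functions. Let $\cE=\frac14\Phi+V_\beta$. By Lemmas \ref{lower} and \ref{cost} and Theorem \ref{var},
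\[
\int\cE\,d\pi\le\min\cE+C\ep^2 .
\]
The translation invariant loop functions form a compact set, on which $\cE$ attains its minimum. Letting $\ep\to0$ shows that this minimum is $\min\cE$.
\end{proof}

\section{Proof of Theorem \ref{main} (Eguchi--Kawai reduction)}\label{mainsec}
\begin{lmm}\label{cover}
Let $L\ge3$ be odd. The lift $\tau\mapsto\tilde\tau$ is a bijection from $\cC_L$ onto the translation invariant elements of $\cC(\tor_L)$. Moreover, $\Phi(\tilde\tau)=L^d\Phi(\tau)$ and $V_\beta(\tilde\tau)=L^dV_\beta(\tau)$.
\end{lmm}
\begin{proof}
Call a loop $l$ in $\bb$ \emph{liftable} if $n(l)\in L\zz^d$. These are the projections of the loops in $\tor_L$, so the lift is injective on $\cC_L$. Putting the same matrix on all parallel edges shows that $\tilde\tau\in\cC(\tor_L)$. Conversely, given a configuration $Q$ on $\tor_L$, let $\hat Q_\mu$ be the block matrix whose $(y,y+\hat\mu)$ block is $Q_{(y,y+\hat\mu)}$ for each vertex $y$, with all other blocks zero. Here $\hat\mu$ is the $\mu$th unit vector. Cycles of odd length are even permutations, so $\hat Q_\mu\in G_{NL^d}$. The number $\tau_{\hat Q}(l)$ is zero if $l$ is not liftable, and otherwise it is the average of $\tau_Q$ over the $L^d$ lifts of $l$. Taking limits proves surjectivity.

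The claim about $V_\beta$ is clear. For $\Phi$, split a simple field on $\bb$ as $F+F'$, where $F$ contains the liftable loops. If a loop is not liftable, then in each of its splittings one piece is not liftable. Hence $\mathbb{S}_\tau(F')=0$. Also $\mathbb{M}_\tau(F+F')=\mathbb{M}_\tau(F)+\mathbb{M}_\tau(F')$. So we may take $F'=0$ in \eqref{phidef}.

On $\tor_L$, the function $2\mathbb{S}_{\tilde\t\tau}-\mathbb{M}_{\tilde\tau}$ is concave and translation invariant. By averaging, we may restrict to translation invariant simple fields. These are exactly the lifts $\tilde F$ of the fields $F$ made of liftable loops. Clearly $\mathbb{M}_{\tilde\tau}(\tilde F)=L^d\,\mathbb{M}_\tau(F)$. A splitting $l=ae_\mu b$ contributes to $\mathbb{S}_\tau(F)$ only if $a$ is liftable. This happens exactly when that occurrence of $e_\mu$ lifts to the marked edge of the torus. The same reasoning applies to $l=ae_\mu^{-1}b$. Thus $\mathbb{S}_{\tilde\tau}(\tilde F)=L^d\,\mathbb{S}_\tau(F)$.
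\end{proof}

Part (c) of Theorem \ref{main} follows from Theorem \ref{var}, Proposition \ref{invariant} and Lemma \ref{cover}.

For (a), note that deleting a plaquette from the potential changes the lowest eigenvalue by at most $\beta$. Edges that lie in no plaquette contribute nothing to it. Cut the torus of side $LL'$ into boxes of side $L$, and compare each box with $\tor_L$. Then do the same with $L'$. This gives
\begin{equation}\label{thermo}
\bigl|L^{-d}\En_N(\tor_L,V_\beta)-L'^{-d}\En_N(\tor_{L'},V_\beta)\bigr|\le C(d)\,\beta\Bigl(\frac1L+\frac1{L'}\Bigr)
\end{equation}
for all $N$ and all $L,L'\ge3$. By (c), it therefore suffices to show that $\min_{\cC_{L'}}\cE_\beta\to\en(\beta)$ as $L'\to\infty$ through odd values. These minima are at most $\en(\beta)$, because $\cC_\infty\subseteq\cC_{L'}$. Any limit point of the minimizers lies in $\cC_\infty$, so lower semicontinuity gives the reverse inequality. In particular, $\en(\beta)\le\beta\binom d2$ is finite.

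For (b), Theorem \ref{var} shows that the inner limit is $\min(\cE_\beta+KU)$, which is at most $\en(\beta)$. Since $\cE_\beta$ is bounded below, $U$ is $O(1/K)$ at the minimizers. So their limit points lie in $\cC_\infty$, and lower semicontinuity again completes the proof. \qed

\section{Proofs of the corollaries}\label{corsec}
\begin{proof}[Proof of Corollary \ref{plaq}]
By symmetry, all plaquettes have the same expectation. Call it $w_N$. Using the ground state at $\beta$ as a trial state at $\beta'\ge0$, we get
\[
L^{-d}\En_N(\tor_L,V_{\beta'})\le L^{-d}\En_N(\tor_L,V_\beta)-\tbinom d2(\beta'-\beta)\,w_N .
\]
Pass to the limit by Theorem \ref{main}(a), and then let $\beta'\to\beta$ from both sides. The argument on $\bb$ is the same, with Theorem \ref{main}(b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{factor}]
By Theorem \ref{var}, $\tau_Q\to\tau$ in probability. This gives the first claim, and Theorem \ref{main}(c) gives the second. For the third, the minimum of $\frac14\Phi+V$ is a concave Lipschitz function of $b\in\ell^1$. By Mazur's theorem \cite{phelps}, a continuous concave function on a separable Banach space is G\^ateaux differentiable on a dense $G_\delta$ set. Each minimizer $\tau$ defines a supergradient $b\mapsto\re\sum b_l\tau(l)$, and this functional determines $\tau$. So the minimizer is unique at every point of differentiability.
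\end{proof}

\begin{proof}[Proof of Corollary \ref{fail}]
On $\tor_L$, let $n=\binom d2L^d$ and $S=\sum_p\re\tr Q_p$. Then $\cL S=-4S$. The gradient of $\re\tr Q_p$ in one edge has norm at most $|Q_p-1|$, and each edge lies in $2(d-1)$ plaquettes. Hence $|\nabla S|^2\le16(d-1)(n-S)$. Apply \eqref{ibp} with $F=-\lambda\nabla S$, where $\lambda>0$ solves $2\lambda+4(d-1)\lambda^2=\beta$. This gives
\[
\En_N(\tor_L,V_\beta)+\beta n\ge\ee\bigl(2\lambda S+(\beta-4(d-1)\lambda^2)(n-S)\bigr)=2\lambda n .
\]
Since $\lambda\ge c\beta^{1/2}$, the first inequality follows from Theorem \ref{main}(a).

On $\bb$, let $\rho$ be the heat kernel at time $t\le1$, started from the identity configuration. The manifold $M_N$ has dimension $dD$ and nonnegative Ricci curvature. The Li--Yau inequality \cite{ly} for $\cL$ reads $D^{-1}|\nabla\log\rho|^2-\partial_t\log\rho\le dD/(2t)$. Integrating it against $\rho$ gives $I(\rho)\le d/(2t)$. The function $1-\re\tr Q_p=\frac12|Q_\mu Q_\nu-Q_\nu Q_\mu|^2$ vanishes to fourth order at the identity. By \eqref{heatexp}, its expectation under $\rho$ is $O(t^2)$ in the limit $N\to\infty$. Taking $t=\beta^{-1/3}$ gives the second inequality. For large $\beta$ we conclude that $\min\cE_\beta<\min_{\cC_\infty}\cE_\beta$, which is the last claim.
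\end{proof}

\section{Open problems}\label{open}
\begin{enumerate}[1.]
\item Does the free energy of Wilson's isotropic action converge at every coupling? There the entropy itself must be computed, whereas we needed only its rate of growth under the heat flow.
\item Does $\cE_\beta$ have a unique minimizer on $\cC_\infty$ for all but countably many $\beta$?
\item Is $\en$ analytic on $(0,\infty)$? A first order transition is expected for $d=3$.
\item Can a finite $K$, or finitely many double-trace terms, be used in Theorem \ref{main}(b)?
\item Can the potential between static quarks, and hence confinement, be read off from a minimizer?
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{aakr} A. Agarwal, L. Akant, G. S. Krishnaswami and S. G. Rajeev. Collective potential for large-$N$ Hamiltonian matrix models and free Fisher information. arXiv:hep-th/0207200.
\bibitem{bgl} D. Bakry, I. Gentil and M. Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators.} Springer, 2014.
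\bibitem{bhn} G. Bhanot, U. M. Heller and H. Neuberger. The quenched Eguchi--Kawai model. \emph{Phys. Lett. B} 113 (1982), 47--50.
\bibitem{bcg} P. Biane, M. Capitaine and A. Guionnet. Large deviation bounds for matrix Brownian motion. \emph{Invent. Math.} 152 (2003), 433--459.
\bibitem{bcs} J. Borga, S. Cao and J. Shogren-Knaak. Surface sums for lattice Yang--Mills in the large-$N$ limit. Preprint, 2024.
\bibitem{cps} S. Cao, M. Park and S. Sheffield. Random surfaces and lattice Yang--Mills. arXiv:2307.06790.
\bibitem{cebron} G. C\'ebron. Free convolution operators and free Hall transform. \emph{J. Funct. Anal.} 265 (2013), 2645--2708.
\bibitem{chatterjee} S. Chatterjee. Rigorous solution of strongly coupled $SO(N)$ lattice gauge theory in the large $N$ limit. \emph{Comm. Math. Phys.} 366 (2019), 203--268.
\bibitem{dabrowski} Y. Dabrowski. A free stochastic partial differential equation. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 50 (2014), 1404--1455.
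\bibitem{dhk} B. K. Driver, B. C. Hall and T. Kemp. The large-$N$ limit of the Segal--Bargmann transform on $\mathbb{U}_N$. \emph{J. Funct. Anal.} 265 (2013), 2585--2644.
\bibitem{ek} T. Eguchi and H. Kawai. Reduction of dynamical degrees of freedom in the large-$N$ gauge theory. \emph{Phys. Rev. Lett.} 48 (1982), 1063--1066.
\bibitem{fils} J. Fr\"ohlich, R. Israel, E. H. Lieb and B. Simon. Phase transitions and reflection positivity. I. \emph{Comm. Math. Phys.} 62 (1978), 1--34.
\bibitem{fss} J. Fr\"ohlich, B. Simon and T. Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} 50 (1976), 79--95.
\bibitem{gjnp} W. Gangbo, D. Jekel, K. Nam and A. Z. Palmer. Large $n$-limit of matrix control problems and non-commutative controls. arXiv:2511.22804.
\bibitem{jafarov} J. Jafarov. Wilson loop expectations in $SU(N)$ lattice gauge theory. Preprint, 2016.
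\bibitem{jekel18} D. Jekel. An elementary approach to free entropy theory for convex potentials. arXiv:1805.08814.
\bibitem{jekel26} D. Jekel. On counterexamples to the unification of free entropy. arXiv:2610.27243.
\bibitem{jekelpi} D. Jekel and J. Pi. An elementary proof of the inequality $\chi\le\chi^*$ for conditional free entropy. arXiv:2305.02574.
\bibitem{js} A. Jevicki and B. Sakita. The quantum collective field method and its application to the planar limit. \emph{Nucl. Phys. B} 165 (1980), 511--527.
\bibitem{mip} Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen. MIP*=RE. arXiv:2001.04383.
\bibitem{kls} T. Kennedy, E. H. Lieb and B. S. Shastry. Existence of N\'eel order in some spin-1/2 Heisenberg antiferromagnets. \emph{J. Stat. Phys.} 53 (1988), 1019--1030.
\bibitem{ks} J. Kogut and L. Susskind. Hamiltonian formulation of Wilson's lattice gauge theories. \emph{Phys. Rev. D} 11 (1975), 395--408.
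\bibitem{kuy} P. Kovtun, M. \"Unsal and L. G. Yaffe. Volume independence in large $N_c$ QCD-like gauge theories. \emph{JHEP} 06 (2007), 019.
\bibitem{lemoine} T. Lemoine. The heat-kernel master field on $\zz^d$ at strong coupling. arXiv:2606.28945.
\bibitem{levy} T. L\'evy. The master field on the plane. \emph{Ast\'erisque} 388 (2017).
\bibitem{ly} P. Li and S.-T. Yau. On the parabolic kernel of the Schr\"odinger operator. \emph{Acta Math.} 156 (1986), 153--201.
\bibitem{liu} X. Liu. Collective bootstrap for matrix quantum mechanics. arXiv:2610.38716.
\bibitem{nissim} R. Nissim. $U(N)$ lattice Yang--Mills in the 't Hooft regime. Preprint, 2025.
\bibitem{openai} OpenAI. A finite-entropy separation of microstates and nonmicrostates free entropy. Preprint, 2026.
\bibitem{os} K. Osterwalder and E. Seiler. Gauge field theories on a lattice. \emph{Ann. Physics} 110 (1978), 440--471.
\bibitem{phelps} R. R. Phelps. \emph{Convex Functions, Monotone Operators and Differentiability.} Second edition, Springer, 1993.
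\bibitem{szz} H. Shen, R. Zhu and X. Zhu. A stochastic analysis approach to lattice Yang--Mills at strong coupling. \emph{Comm. Math. Phys.} 400 (2023), 805--851.
\bibitem{shl} D. Shlyakhtenko. Lower estimates on microstates free entropy dimension. \emph{Anal. PDE} 2 (2009), 119--146.
\bibitem{thooft} G. 't Hooft. A planar diagram theory for strong interactions. \emph{Nucl. Phys. B} 72 (1974), 461--473.
\bibitem{uy} M. \"Unsal and L. G. Yaffe. Center-stabilized Yang--Mills theory: confinement and large $N$ volume independence. \emph{Phys. Rev. D} 78 (2008), 065035.
\bibitem{v2} D. Voiculescu. The analogues of entropy and of Fisher's information measure in free probability theory, II. \emph{Invent. Math.} 118 (1994), 411--440.
\bibitem{v5} D. Voiculescu. The analogues of entropy and of Fisher's information measure in free probability theory, V. \emph{Invent. Math.} 132 (1998), 189--227.
\bibitem{v6} D. Voiculescu. The analogues of entropy and of Fisher's information measure in free probability theory, VI. \emph{Adv. Math.} 146 (1999), 101--166.
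\bibitem{wilson} K. G. Wilson. Confinement of quarks. \emph{Phys. Rev. D} 10 (1974), 2445--2459.
\bibitem{yaffe82} L. G. Yaffe. Large $N$ limits as classical mechanics. \emph{Rev. Mod. Phys.} 54 (1982), 407--435.
\bibitem{yaffe26} L. G. Yaffe. Resurrecting the coherent state variational algorithm for large $N$ gauge theories. arXiv:2601.20150.
\end{thebibliography}

\end{document}
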